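\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{note}[theorem]{Note}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}{Definition}

\title{Strong Embeddings of Highly Connected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a $2$-connected plane graph every face is bounded by a cycle, and the dual is again $2$-connected. On higher surfaces no connectivity forces either property for all embeddings. Does some connectivity force them for at least one embedding? The Strong Embedding Conjecture says that $2$-connectedness is enough. In this article we prove the conjecture for all graphs whose connectivity exceeds an absolute constant, with no restriction on the order, the degrees or the genus. We also prove that in a highly connected simple Eulerian graph every cycle decomposition is a colour class of a face $2$-coloured strong embedding.
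\end{abstract}

\section{Introduction}

An embedding of a graph in a closed surface is \emph{strong} if every face is a disc bounded by a cycle. The dual of a strong embedding is again strong, so it is loopless and $2$-connected (see Mohar \cite{moh}). For arbitrary embeddings the situation is very different. Bokal, Brinkmann and Zamfirescu \cite{bbz} showed that graphs of arbitrarily high connectivity can have a simple dual with a cutvertex, and the genus at which this first happens was studied further in \cite{bnv,sun}. So connectivity says little about the dual of a given embedding. Whether it guarantees that a good embedding \emph{exists} is an old problem:

\begin{conjecture}[Strong Embedding Conjecture \cite{hag,jae}]\label{con:sec}
Every $2$-connected graph has a strong embedding in some closed surface.
\end{conjecture}

The faces of a strong embedding form a cycle double cover. For cubic graphs the converse holds, so for them the conjecture follows from OpenAI's recent proof of the Cycle Double Cover Conjecture (see \cite{gee,oum}). At a vertex of larger degree, however, the discs bounded by the cycles of a double cover can close up several times and form a pinch point. For graphs that are not cubic, the known cases include doubly toroidal graphs \cite{zha}, graphs without a $V_8$-minor \cite{rz}, and explicit families such as complete graphs with triangular embeddings; see also \cite{ez}. To our knowledge, no constant connectivity was known to be sufficient.

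Our main result (Theorem~\ref{thm:main}) is that \emph{there is a constant $\kappa$ such that every $\kappa$-connected graph has a strong embedding}. For simple Eulerian graphs, one colour class of a face $2$-colouring can even be prescribed arbitrarily (Theorem~\ref{thm:euler}). The closest results of the latter kind are due to Ellingham and Ellis-Monaghan \cite{eem}, who complete a decomposition into closed trails to an embedding by an Euler tour, and to Ulyanov \cite{uly}, who finds a cycle decomposition avoiding the transitions of a given Euler tour. Unlike in \cite{bbz}, our surfaces may be nonorientable. The proof does not use the cycle double cover theorem.

We work with \emph{universal} graphs. These are the Eulerian graphs in which every decomposition into closed trails can be completed to an embedding by cycles. Most of the article shows that if average degree $d$ forces a universal subgraph of large minimum degree, then connectivity $O(d^4)$ forces an Eulerian graph to be universal. Suitable regular bipartite graphs are universal, but no constant average degree forces a regular subgraph of degree at least $3$ \cite{prs}. A graph without such a subgraph contains a very unbalanced bipartite graph, and the paths of length two between vertices of its small side form a much denser graph with fewer vertices. We apply induction to that graph. In this way universality at connectivity $K$ for smaller graphs gives universal subgraphs at average degree $K^{o(1)}$, and the induction closes if $K$ is a large constant.

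\section{Notation and basic results}

Graphs are finite and may have multiple edges. Two parallel edges form a cycle. Loops occur only temporarily, where we say so. An edge set is identified with the subgraph it forms. A graph is \emph{even} if all degrees are even, and $\partial(X)$ is the number of edges leaving a vertex set $X$.

\begin{itemize}
\item If $T$ is a connected spanning subgraph disjoint from an edge set $E$, then $E$ can be made even by adding a subset of $T$. We call this \emph{completing $E$ in $T$}.

\item A \emph{half-edge} at $v$ is an incidence of an edge with $v$. The two half-edges of a cycle at $v$ form its \emph{angle} at $v$.

\item A \emph{system} is an even graph together with a partition of the half-edges at each vertex into \emph{classes}. It is an \emph{even system} if all classes have even size, and a \emph{paired system} if all have size two. Given further sets of half-edges at $v$, the \emph{merged classes} are the components of the hypergraph formed by the classes and these sets.

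\item A \emph{solution} of a system is a decomposition into cycles whose angles leave at most one merged class at each vertex. A system \emph{reduces} to another if it has a solution whenever the other does.

\item An even graph is \emph{universal} if every paired system on it has a solution. The same then holds for every even system on it.

\item Let the half-edges at each vertex of an even graph $R$ be partitioned into \emph{blocks}. The partition is \emph{flexible} if an even system on $R$ has a solution whenever the blocks leave at most one merged class at each vertex. For a universal graph, the partition with one block at each vertex is flexible.

\item To \emph{remove} edge-disjoint cycles from a system, we merge the classes along their angles and delete their edges. If we remove an even subgraph without saying more, we use an arbitrary cycle decomposition. To remove a subgraph \emph{with a flexible partition}, we merge along the blocks instead. A removal is \emph{safe} if at each vertex with more than one merged class, every merged class keeps a half-edge.
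\end{itemize}

A safe removal of cycles keeps even systems even and paired systems paired.

\begin{lemma}\label{lem:reduce}
Each of the following operations is a reduction:
\begin{description}
\item[(a)] a safe removal of cycles;
\item[(b)] a safe removal of a subgraph $R$ with a flexible partition from an even system;
\item[(c)] uniting two classes that are the only odd classes at their vertex.
\end{description}
\end{lemma}

\begin{proof}
Part (a) is immediate. For (b), take a solution of the new system and remove its cycles from the old one. This is safe, and it leaves an even system on $R$ in which the blocks merge all classes at each vertex. That system has a solution. For (c), note that the merged classes of a cycle decomposition are unions of angles. They have even size, so the two odd classes are merged in any case.
\end{proof}

As in \cite{jor,gjkv}, we handle vertex connectivity by means of rigidity. A \emph{frame} on a set $V$ of at least three vertices is a graph with $2|V|-3$ edges in which any $j\ge2$ vertices span at most $2j-3$ edges. Frames are $2$-connected, and they are the bases of the two-dimensional rigidity matroid. A graph is \emph{rigid} if it is a single edge or contains a spanning frame. The maximal rigid subgraphs of an edge set $A$ partition $A$, and if $V_1,V_2,\dots$ are their vertex sets, the rank of $A$ is
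\begin{equation}\label{eq:rank}
\rho(A)=\sum_j(2|V_j|-3)
\end{equation}
(see \cite{ly}). The frames we choose in a graph are always spanning and pairwise edge-disjoint. A graph has \emph{strength} $t$ if it contains $t$ frames.

We use the matroid union, base packing and intersection theorems and Rado's transversal theorem in their standard forms \cite{sch}.

\begin{lemma}\label{lem:thin}
Let $M_1,\dots,M_m$ be matroids on disjoint sets, where $M_j$ has $at_j$ disjoint bases.
\begin{description}
\item[(a)] Given disjoint sets $P_1,P_2,\dots$, one can select $t_j$ disjoint bases of each $M_j$ so that at most $\lceil|P_i|/a\rceil$ elements of each $P_i$ are selected.
\item[(b)] Given a graph of maximum degree $\Delta$ on the elements, with $a\ge4^\Delta$, one can select $t_j$ disjoint bases of each $M_j$ so that no two selected elements are adjacent.
\end{description}
\end{lemma}

\begin{proof}
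Let $N$ be the direct sum of the $t_j$-fold unions of the $M_j$. The vector with value $1/a$ on the given bases and $0$ elsewhere lies in the base polytope of $N$. It also lies in the polytope of the partition matroid described in (a). The intersection of two matroid polytopes is integral, which gives (a). For (b), split the graph into $2\Delta$ matchings and apply (a) with $a=2$ to each in turn.
\end{proof}

We will treat the colour classes of a proper colouring one at a time, so we need many frames with few colours. The count in the next proof follows Lov\'asz and Yemini \cite{ly}.

\begin{lemma}\label{lem:colour}
Every $400t$-connected simple graph has a $4$-colourable spanning subgraph of strength $t$.
\end{lemma}

\begin{proof}
Let $B$ be a maximum cut of the graph $(V,E)$, so $B$ has minimum degree at least $200t$. Let $f$ be the rank function of the matroid in which a set is independent if its part outside $B$ is a forest. Independent sets are $4$-colourable. By matroid union and intersection it suffices to show
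\[
f(E\setminus A)\ge t\,(2|V|-3-\rho(A))
\]
for every flat $A$ of the rigidity matroid. Let the $V_j$ be as in (\ref{eq:rank}). All edges inside a $V_j$ belong to $A$, and we may assume $V_j\ne V$.

Call a vertex \emph{loose} if it is incident with an edge outside $A$. Let $\omega(v)$ be the degree of $v$ in $B\setminus A$, plus one if $v$ is loose. Both $B\setminus A$ and a spanning forest of $E\setminus A$ are independent, so $\sum_v\omega(v)\le4f(E\setminus A)$. Put
\[
\chi(v)=2-\sum_{j:\,v\in V_j}\Bigl(2-\frac3{|V_j|}\Bigr).
\]
Each term of the sum is at least $\frac12$, and $\sum_v\chi(v)=2|V|-\rho(A)$. We show that $\sum_v\omega(v)\ge4t\sum_v\chi(v)$.

Call $V_j$ \emph{large} if $|V_j|\ge20t$. Let $v$ be in no large set. If it is in at least four sets, then $\chi(v)\le0$. Otherwise $\omega(v)\ge140t$, while $\chi(v)\le2$.

Let $s_j$ be the number of vertices that $V_j$ shares with other sets. The vertices in large sets have total $\chi$ at most $\sum(3-s_j/2)$, summed over the large sets. Suppose that $V_j$ is large and $s_j\le5$. Either all its unshared vertices are loose, or its loose and shared vertices form a vertex cut. In both cases it has at least $15t>4t\cdot3$ unshared loose vertices. Summing gives the claim.
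\end{proof}

\section{Merging classes with cycles}

In this section we show that a well connected system can be solved up to a bounded number of merged classes at each vertex. We then give a parity tool to merge those that remain.

\begin{note}\label{note:union}
Let $e$ be an edge at a vertex $x$ of a $2$-edge-connected graph. The sets $X$ with $x\notin X$ and $\partial(X)\le3$ that contain the other end of $e$ are closed under union.
\end{note}

\begin{proof}
Let $X,Y$ be such sets, neither containing the other. Because of $e$ we have
\[
4\le\partial(X\setminus Y)+\partial(Y\setminus X)\le\partial(X)+\partial(Y)-2\le4 .
\]
So $\partial(X)=3$ and $\partial(X\setminus Y)=2$. Then $\partial(X\cap Y)$ is odd, hence at least $3$, and submodularity gives $\partial(X\cup Y)\le3$.
\end{proof}

For a system $J$, let $J_v$ be the graph in which $v$ is replaced by one vertex for each of its classes. To \emph{split off} edges $xu,xw$ means to replace them by an edge $uw$, which may be a loop. Splittings that control all vertex-deleted subgraphs at once were studied in \cite{ds}. We need a version for the graphs $J_v$. Put $c=2000$.

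\begin{lemma}\label{lem:almost}
Let $J$ be an $8$-edge-connected system such that every $J_v$ is $2$-edge-connected. Then $J$ has a cycle decomposition that leaves at most $c$ merged classes at each vertex.
\end{lemma}

\begin{proof}
We use induction on the number of edges. A single vertex is trivial.

\emph{Case 1: all degrees are at least $c$.} There is a subgraph $Q$ consisting of an $8$-edge-connected graph $Q_0$ on $V(Q)$, with every $Q_0-v$ $2$-edge-connected or a single vertex, and at least $5|V(Q)|$ further edges. Indeed, $18$ parallel edges will do. If there are none, the underlying simple graph has minimum degree at least $104$, so by Mader's theorem \cite{mad} it has a $26$-connected subgraph $Q$. This has an $8$-connected spanning subgraph with at most $8|V(Q)|$ edges \cite{ni}.

For $v\in V(Q)$, contract $Q-v$ in $J_v$ to a vertex $x$. Two edges of $Q$ \emph{clash} at $v$ if their classes at $v$ lie in a set $X\not\ni x$ with $\partial(X)\le3$. By Note~\ref{note:union} an edge clashes with at most two others at each end. So $Q\setminus Q_0$ contains $|V(Q)|$ edges without a clash, and these contain a cycle. Remove it. As $Q_0$ remains, the graph is still $8$-edge-connected, and a new cut of size at most $1$ in some $J_v$ could only come from a clash at $v$. In particular the removal is safe, and induction applies.

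\emph{Case 2: some vertex $x$ has degree less than $c$.} We split off all edges at $x$ in pairs, keeping loops for the moment. We maintain that
\begin{description}
\item[(a)] every edge cut separating two vertices other than $x$ has at least $8$ edges;
\item[(b)] $J_v$ is $2$-edge-connected for all $v\ne x$.
\end{description}
When $x$ has degree $2$, we suppress it. So let its current degree be $h\ge4$, and fix an edge $e$ at $x$. We show that each of (a) and (b) excludes at most $h/2-1$ partners for $e$, so that a partner remains. For a set $X\not\ni x$, let $E_X$ be the set of edges from $x$ to $X$.

All cuts of $J$ are even. So a partner $f$ violates (a) only if $e,f\in E_X$ for a proper subset $X$ of $V(J)-x$ with $\partial(X)=8$. Two such sets with $e\in E_X\cap E_Y$ are nested, as otherwise $16\le\partial(X\setminus Y)+\partial(Y\setminus X)\le14$. The largest has $|E_X|\le h/2$, because $\partial(X+x)\ge8$.

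A partner $f$ violates (b) only if $e,f\in E_X$ for a set $X\not\ni x$ in some $J_v$ with $\partial(X)\le3$. Choose such $v$ and $X$ with $|E_X|$ maximal. Then $|E_X|\le h/2$, since for $h=4$ and $|E_X|=3$ the fourth edge would be a bridge of $J_v$. It remains to show that $E_Y\subseteq E_X$ for every other such set $Y$, say in $J_w$. For $w=v$ this follows from Note~\ref{note:union}.

Suppose that $w\ne v$ and $E_Y\not\subseteq E_X$. Then $E_X\not\subseteq E_Y$ by maximality, $e\in E_X\cap E_Y$, and $|E_X\cup E_Y|<h$. Of $X$ and its complement in $J_v-x$, let $X'$ be the set not containing $w$. Of $Y$ and its complement in $J_w-x$, let $Y'$ be the set not containing $v$. Whichever sets these are, some edge lies in $E_{X'}\cap E_{Y'}$. Its other end is neither $v$ nor $w$, so the set $Z$ of vertices of $J-\{v,w,x\}$ in $X'\cap Y'$ is not empty. Apart from edges at $x$, at most one edge leaves $X'$ and at most one leaves $Y'$, so at most two leave $Z$. If $X'=X$ or $Y'=Y$, then $\partial(Z)\le2+3$. Otherwise $\partial(Z+x)\le2+5$. Both contradict (a).

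After the splitting, each loop at a vertex $v$ stands for a cycle on $x$ and $v$. Remove these cycles. This contracts edges of $J_v$, so it is safe at $v$ and preserves the hypotheses. Apply induction to the resulting system on $V(J)-x$. Its cycles correspond to closed trails of $J$ in which only $x$ can be repeated. Cut them into cycles at $x$. This changes no angle elsewhere, and $x$ has fewer than $c$ classes.
\end{proof}

The next lemma uses three matroids in the way Jaeger's proof of the $8$-flow theorem \cite{jae79} uses three cotrees.

\begin{lemma}\label{lem:parity}
Let $L_1,L_2,L_3$ be edge-disjoint graphs on $V$, each containing a frame, and let $W\subseteq V$. For $w\in W$, let $U_w$ be a set of half-edges at $w$ that contains some but not all half-edges of each $L_i$ at $w$. Then there are even subgraphs $C_i\subseteq L_i$ such that for every $w\in W$, some $C_i$ has an odd number of half-edges in $U_w$.
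\end{lemma}

\begin{proof}
The parity of the number of half-edges in $U_w$ is a linear form on the cycle space of $L_i$. These forms define a matroid $M_i$ on $W$. For $X\subseteq W$, divide each $w\in X$ in $L_i$ into two vertices according to $U_w$. Suppose that the new graph has $g$ components. Its cycle space is the common kernel of the forms of $X$, so $X$ has rank $|X|+1-g$. Every component has at least two vertices. Counting the edges of a frame by components gives $2|V|-3\le2(|V|+|X|)-3g$. Hence $X$ has rank at least $|X|/3$ in each $M_i$.

By matroid union, $W=X_1\cup X_2\cup X_3$ with $X_i$ independent in $M_i$. Choose $C_i$ so that all forms of $X_i$ have value $1$.
\end{proof}

\section{From universal subgraphs to universal graphs}

Put $r=2^{c+6}$. Let $K$ be a sufficiently large constant, and put
\[
d=\lceil K^{1/5}\rceil,\qquad p=r(d+2r).
\]
Constants in the $O$-notation do not depend on $K$, so $O(p^4)$ is less than $K$. We consider two statements.
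\begin{description}
\item[$\mathrm D(n)$:] Every graph with at most $n$ vertices and average degree at least $d$ has a universal subgraph of minimum degree at least $r$.
\item[$\mathrm U(n)$:] Every simple even graph with at most $n$ vertices that has a $4$-colourable spanning subgraph of strength $K$ is universal.
\end{description}
Throughout this section \emph{we assume $\mathrm D(n)$, and all graphs have at most $n$ vertices}. The aim is to prove $\mathrm U(n)$.

\begin{lemma}\label{lem:blocks}
Every even $r$-edge-connected graph $R$ has a flexible partition in which each vertex has fewer than $d+2r$ blocks of size less than $r$.
\end{lemma}

\begin{proof}
We begin with two observations. First, disjoint nonempty sets of even size can be merged into one by a perfect matching of their union: arrange them cyclically, match an element of each with an element of the next, and match the rest arbitrarily.

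Second, suppose that $Q\subseteq R$ and $R'=R\setminus Q$ have flexible partitions, and that $Q$ has at most one block at each vertex incident with an edge of $R'$. Then the union of the partitions is flexible. Indeed, take an even system on $R$ whose classes at each vertex are merged into one by all blocks. Removing $Q$ with its partition is safe, and leaves an even system on $R'$ whose classes are merged by the blocks of $R'$. So Lemma~\ref{lem:reduce}(b) applies.

We use induction on the number of edges. A single vertex is trivial. Suppose that all degrees are at least $d+2r$. An $r$-edge-connected spanning subgraph needs at most $r|V(R)|$ edges, so by $\mathrm D(n)$ the other edges contain a universal graph $Q$ of minimum degree at least $r$. Apply induction to $R\setminus Q$ and use the second observation.

Otherwise let $x$ have degree less than $d+2r$. We make all blocks at $x$ singletons, so we only have to solve systems with a single class at $x$. By Lov\'asz's splitting theorem \cite[Problem 6.53]{lov}, the edges at $x$ can be split off in pairs so that the graph on $V(R)-x$ is $r$-edge-connected. Choose a splitting with fewest loops, and let $R'$ be the result with the loops deleted. By induction $R'$ has a partition as required.

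If there are no loops, we use this partition at all vertices other than $x$. A solution on $R'$ gives one on $R$ by cutting closed trails at $x$.

Suppose there is a loop at $v$. Then every pair of the splitting contains an edge to $v$. Otherwise we could replace pairs $(xv,xv),(xw,xw')$ by $(xv,xw),(xv,xw')$, which decreases no cut and gives fewer loops. Let $L$ be the set of edges $xv$ used for loops. If $L$ contains all edges at $x$, then $|L|\ge r$. We make its half-edges at $v$ one block, and the two observations finish the proof.

Otherwise take an edge $e\notin L$ between $x$ and $v$, and add the half-edges of $L$ at $v$ to the block of $e$. This creates no new block of size less than $r$. Take an even system on $R$ whose classes at each vertex are merged into one by the blocks. Unite the classes at $v$ that meet $L+e$, and delete $L$. The corresponding even system on $R'$ has a solution, which gives a cycle decomposition of $R\setminus L$. Let $\{e,g\}$ be its angle at $v$ containing $e$. Merge the original classes at $v$ along all other angles. Every merged class contains a positive even number of half-edges of $L\cup\{e,g\}$, so some perfect matching of these half-edges merges them all. Replace $e$ in its cycle by the edge matched with $g$, and use the other matched pairs as cycles of length two. This is a solution.
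\end{proof}

\begin{definition}
A \emph{marked system} is an even system in which at each vertex at most one class is declared the \emph{main class}, and all other classes have size two. These other classes are the \emph{pairs}, and half-edges in main classes are \emph{free}. The \emph{pair graph} $\Sigma$ has the edges of the system as vertices, and one edge for each pair.
\end{definition}

A paired system is a marked system without main classes. The graph $\Sigma$ has maximum degree at most $2$, and an edge set \emph{contains no pair} if it is independent in $\Sigma$. After a removal of cycles, the merged class containing a main class is the new main class.

\begin{note}\label{note:sparse}
Let $F$ be a $4$-colourable subgraph of a marked system that meets every main class. Then cycles outside $F$ can be removed safely so that the remaining edges outside $F$ form three forests. In particular, the remaining graph is $32$-colourable.
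\end{note}

\begin{proof}
Remove cycles outside $F$ that contain no pair, as long as there are any. Then colour $\Sigma$ properly with three colours. Each colour forms a forest outside $F$.
\end{proof}

The next lemma is the central step. It makes prescribed half-edges free, at the cost of a factor $p$ in the strength of the subgraphs we want to keep.

\begin{lemma}\label{lem:free}
Let $H$ be a marked system with a proper vertex colouring $W_1,\dots,W_{32}$. Let $R$, $Y_1,\dots,Y_{32}$, $S_1,\dots,S_m$ be edge-disjoint spanning subgraphs. Assume that $R$ is even, $r$-edge-connected and contains no pair, that each $Y_i$ has strength $2p^2$, and that $S_j$ has strength $ps_j$. Call a half-edge \emph{new} if it is paired with a half-edge of $R$. Let $A$ consist of the $Y_i$ and all edges with a new half-edge. Suppose that
\begin{description}
\item[(i)] no edge has two new half-edges, and $A$ contains no pair;
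\item[(ii)] either $H$ has no free half-edges and the new half-edges of each $Y_i$ are exactly its half-edges at $W_i$, or each $Y_i$ has no new half-edges and its half-edges at $W_i$ are free.
\end{description}
Then $H$ reduces to a marked system on a spanning subgraph in which the remainder of each $S_j$ has strength $s_j$, and every remaining half-edge that was free or new is free.
\end{lemma}

\begin{proof}
Remove $R$ with a flexible partition from Lemma~\ref{lem:blocks}. This is safe, as every class has a half-edge outside $R$. A block containing a free half-edge is merged with the main class. Every other block leaves a class of the same size, consisting of new half-edges. Call such a class \emph{big} if it has at least $r$ elements and \emph{small} otherwise. Main classes also count as big. All other classes are old pairs. Half-edges in small classes are \emph{special}, and there are fewer than $p$ of them at each vertex.

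By (i), we can apply Lemma~\ref{lem:thin}(a) with one part for the special half-edges at each vertex and one for each big class that is not main. We select $2p$ frames in each $Y_i$ and $s_j$ frames in each $S_j$. At most one special half-edge at each vertex lies on a selected edge, and every big class that is not main has at least $r/2$ unselected edges.

For each $i$ we now choose cycles in three steps. They use only selected frames of $Y_i$ and unselected edges with a new half-edge at $W_i$, each at most once. So all cycles, for all $i$, are edge-disjoint and lie in $A$. As $W_i$ is independent, an unselected edge used for $i$ has only one end in $W_i$. By (ii), the half-edges of the selected frames of $Y_i$ at $w\in W_i$ lie in big classes, except possibly for one special half-edge.

\emph{Step 1.} Take $p$ frames $T_1,\dots,T_p$. At each $w\in W_i$, give the unselected special half-edges distinct indices $j\le p$ such that $T_j$ has no special half-edge at $w$. Complete the edges of index $j$ in $T_j$ and decompose the result into cycles. Now every unselected special half-edge at $W_i$ forms an angle with a half-edge from a big class.

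\emph{Step 2.} Take four frames, together with two unselected edges from every big class at $W_i$ that is not main. Complete their union in a fifth frame to a graph $J$. At $w\in W_i$ use the restrictions of the big classes to $J$ as classes, adding the special half-edge, if present, to one of them. At all other vertices use one class. Every class has at least two elements and frames are $2$-connected, so Lemma~\ref{lem:almost} applies. Undoing the addition of the special half-edge creates at most one more merged class. So the cycles obtained merge the big classes at $w$ into at most $c+1$ \emph{groups}.

\emph{Step 3.} At each $w\in W_i$, list the unions of some but not all groups, each both with and without the selected special half-edge if there is one. The list has at most $2^{c+2}$ entries. For each $j\le2^{c+2}$ form three graphs, each consisting of a frame and one unselected edge from every big class at $W_i$ that is not main. They meet all big classes at $W_i$. Apply Lemma~\ref{lem:parity} to the $j$-th entries of the lists, and decompose the even subgraphs into cycles. For every listed set, some angle now has exactly one half-edge in it. If a merged class contained some but not all big classes at $w$, it would agree with a listed set on the half-edges used in this step, which is impossible. So all big classes at $w$ are merged.

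We have used $2+3\cdot2^{c+2}\le r/2$ unselected edges of a big class and $p+5+3\cdot2^{c+2}<2p$ frames of $Y_i$. Remove all the cycles. Every old pair keeps a half-edge by (i), and the merged big class at $w\in W_i$ keeps one in an unused frame of $Y_i$. So the removal is safe.

Declare the merged big class to be main. It has absorbed every small class, except possibly one consisting of a single unused selected half-edge. All other classes have size two. So in the exceptional case this singleton and the main class are the only odd classes at their vertex, and we unite them by Lemma~\ref{lem:reduce}(c).
\end{proof}

\begin{lemma}\label{lem:finish}
A marked system has a solution if it contains a $4$-colourable spanning subgraph $F$ of strength $65p^2$ all of whose half-edges are free.
\end{lemma}

\begin{proof}
Apply Note~\ref{note:sparse} and take a proper colouring $W_1,\dots,W_{32}$. Orient the three forests so that each vertex has at most three outgoing half-edges. We first make these free.

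Fix $i$. At every $w\in W_i$ with an outgoing half-edge that is not free, pick a pair containing one. As $W_i$ is independent, the edges of the picked pairs induce a union of two matchings in $\Sigma$, which is bipartite. So we can choose one edge from each picked pair such that the chosen set contains no pair. Complete it in an unused frame of $F$ and remove the result. This is safe. At $w$ the chosen half-edge forms an angle with a free one, so the picked pair joins the main class. Do this three times for each $i$. Afterwards every edge has a free half-edge.

Now take one edge from every pair and $r$ frames of $F$, and complete their union in another frame to a graph $R$. Take the $Y_i$ from the remaining frames, which is possible as $96+r+1\le p^2$. Lemma~\ref{lem:free} applies with $m=0$ and leaves a system with only free half-edges. Any cycle decomposition of it is a solution.
\end{proof}

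\begin{lemma}\label{lem:DU}
$\mathrm D(n)$ implies $\mathrm U(n)$.
\end{lemma}

\begin{proof}
Take a paired system on a graph as in $\mathrm U(n)$, with $4$-colourable subgraph $F$. Apply Note~\ref{note:sparse} and fix a proper colouring $W_1,\dots,W_{32}$. We use Lemma~\ref{lem:free} twice to make both ends of many edges of $F$ free. The graph is simple, so $\Sigma$ never has a cycle of length two. Call an edge set \emph{spaced} if its members have pairwise distance at least $7$ in the current pair graph. By Lemma~\ref{lem:thin}(b), passing to frames whose union is spaced costs only a constant factor in strength.

\emph{Triangles.} Choose in $F$ a subgraph $Y$ of strength $\Omega(K)$ and a further frame $T$ such that $Y\cup T$ is spaced. From each triangle of $\Sigma$ that meets $Y$, take a member not in $Y$. Complete these edges in $T$ and remove the result. It is spaced, so the removal is safe.

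The cycles of $\Sigma$ that lose a member fall into paths with at least two vertices each, and the new cycles are concatenations of these paths. A new triangle would be a path with three vertices closed on itself. Such a path comes from a $4$-cycle that has lost one member $e$. Its two end half-edges lie at different ends of $e$, so they are not paired. Hence no edge of $Y$ now lies in a triangle of $\Sigma$.

\emph{The first end.} In $Y$ choose edge-disjoint subgraphs $Y_1,\dots,Y_{32}$ of strength $2p^2$, subgraphs $S_0,\dots,S_{32}$ of strength $\Omega(K)$, and $r+1$ further frames, with spaced union. Designate the half-edges of $Y_i\cup S_i$ at $W_i$ for $i\ge1$, and on each edge of $S_0$ the half-edge at the end of smaller colour. Let $R$ consist of the edges paired with designated half-edges and $r$ of the further frames, completed in the last one.

Every chosen edge accounts for at most one edge of $R$, which is equal to it or adjacent to it in $\Sigma$. That edge of $R$ gives one new half-edge to each of its two neighbours in $\Sigma$, and these neighbours are distinct and nonadjacent. Together with the spacing, this shows that $R$ contains no pair and that (i) and the first alternative of (ii) hold. After Lemma~\ref{lem:free}, all $S_i$ have strength $\Omega(K/p)$. For $i\ge1$ the half-edges of $S_i$ at $W_i$ are free, and every edge of $S_0$ has a free half-edge.

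\emph{The second end.} Choose $Y_i'\subseteq S_i$ of strength $2p^2$ for $i\ge1$, and in $S_0$ a subgraph $S'$ of strength $\Omega(K/p)$ and $r+1$ further frames, again with spaced union. Designate the half-edges of $S'$ that are not free, and construct $R$ as before. Every edge of $S_0$ lies in a path component of $\Sigma$, so (i) holds as before. The second alternative of (ii) holds by the spacing. Lemma~\ref{lem:free} leaves a subgraph of $S'\subseteq F$ of strength $\Omega(K/p^2)\ge65p^2$ whose half-edges are all free. Now apply Lemma~\ref{lem:finish}.
\end{proof}

\section{Universal subgraphs of dense graphs}

To close the induction we need two kinds of universal graphs.

\begin{lemma}\label{lem:regular}
Every $2^j$-regular bipartite graph with $j\ge1$ is universal.
\end{lemma}

\begin{proof}
For $j=1$ this is trivial. For $j>1$, the cycles of $\Sigma$ are closed trails in a bipartite graph, so they have even length. Taking every second edge gives a $2^{j-1}$-regular subgraph that contains no pair. Remove it and apply induction.
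\end{proof}

Put $k=r+2$ and $b=1+4^k(K+9k)$, so that $b=O(K)$.

\begin{lemma}\label{lem:unbalanced}
Assume $\mathrm U(n-1)$. Let $G$ be a simple bipartite graph without $4$-cycles, with at most $n$ vertices and with sides $X,S$ such that $|X|>2b|S|$. Let $S$ be coloured with two colours, and let every $x\in X$ have degree $k$ and at least six neighbours of each colour. Then $G$ has a universal subgraph of minimum degree at least $r$.
\end{lemma}

\begin{proof}
Replace $S$ by a minimal subset, of size at least two, that contains the neighbourhoods of more than $b(2|S|-3)$ vertices of $X$. Replace $X$ by these vertices.

For $x\in X$, let $B_x$ be the complete bipartite graph between the two colours in its neighbourhood. These graphs are edge-disjoint. The graph $B_x$ stays rigid when a matching is deleted, as it then still contains a $K_{3,3}$ in which every other vertex has at least two neighbours. For $A\subseteq X$, let $\rho(A)$ be the rank of $\bigcup_{x\in A}B_x$. If $\rho(A)<2|S|-3$, then (\ref{eq:rank}) and the minimality of $S$ give $|A|\le b\rho(A)$. So for all $A\subseteq X$,
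\begin{equation}\label{eq:dense}
|X\setminus A|\ge b\,(2|S|-3-\rho(A)).
\end{equation}

Call a subset of $X$ independent if its members $x$ have \emph{representatives} in $B_x$ that form an independent set of the rigidity matroid. By Rado's theorem this is a matroid in which $Z\subseteq X$ has rank $\min_{A\subseteq Z}(\rho(A)+|Z\setminus A|)$. It does not change if a matching is deleted from each $B_x$. By (\ref{eq:dense}) and the base packing theorem, it has rank $2|S|-3$ and has $b$ disjoint bases. The representatives of a base form a frame on $S$. We identify a representative $ss'$ of $x$ with the path $sxs'$.

Delete paths of one such frame so that all degrees in $S$ become even, and call the resulting graph $Q$. Degrees in $X$ are $k$ or $k-2$, and degrees in $S$ are at least $b-1$. We show that $Q$ is universal. Given a paired system on $Q$, we remove cycles until all vertices of $X$ have degree at most $2$.

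Join two vertices of $X$ if edges incident with them are paired at a vertex of $S$. This graph has maximum degree at most $k$. Apply Lemma~\ref{lem:thin}(b) to the other $b-1$ bases to select $K+9k$ bases in which no two vertices are joined. Choose the representatives $sxs'$ so that $xs$ and $xs'$ are not paired at $x$. Call $k$ of these bases \emph{auxiliary} and the others \emph{reserved}.

\emph{Reserved vertices.} At a reserved vertex $x$, extend the angle of its representative to a perfect matching of the half-edges that merges all pairs. Number the other members of this matching $1,\dots,k/2-1$, and regard them as paths of length two. For each $j$, complete the paths numbered $j$ to an even graph with paths of the $j$-th auxiliary frame. Remove all these graphs. This is safe in $X$ by the choice of the angles. It is safe in $S$ because every pair there has an edge to an unselected vertex. Each reserved vertex is left with just its representative, which we call a \emph{reserved path}.

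\emph{The other vertices.} We show how to lower by two the degree of every vertex of $X$ of degree at least $4$, at the cost of $16$ reserved frames. Choose two pairs at each such vertex. Their edges induce in $\Sigma$ cycles and paths with an even number of vertices. Each of these components has two \emph{halves}, obtained by taking every second member. Any union $C$ of one half from each component contains no pair and has degree $2$ at the vertices in question. A path component is a trail with both ends in $S$, and each half contains exactly one of its end edges.

Let two distinct reserved paths conflict if they form a pair at a vertex of $S$, or if they are paired with the two ends of the same path component. Each conflicts with at most two others, so by Lemma~\ref{lem:thin}(b) any $16$ reserved frames contain a frame $T$ without conflicts. If exactly one end of a path component is paired with $T$, choose for $C$ the half that avoids this end. If both ends are, then they are paired with the same path $P$ of $T$. Exchanging the halves of the component then has the same effect on the parities in $S$ as adding $P$. Now complete $C$ with paths of $T$, exchanging halves instead of adding $P$ whenever such a $P$ is called for. The result is even and contains no pair, except at vertices of degree $2$. So it can be removed safely.

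After at most $k/2$ rounds all degrees in $X$ are at most $2$, and $K$ reserved frames are intact. Suppress the vertices of degree $2$ in $X$ and discard the isolated ones. This gives a paired system on a simple even graph on $S$ with a bipartite spanning subgraph of strength $K$. It has a solution by $\mathrm U(n-1)$.
\end{proof}

We also need the following two results on simple graphs.

\begin{theorem}[Janzer and Sudakov \cite{js}]\label{thm:js}
For every $r$ there is a constant $C$ such that every graph with maximum degree at most $\Delta$, where $\Delta\ge3$, and average degree at least $C\log\log\Delta$ has an $r$-regular subgraph.
\end{theorem}

\begin{theorem}[Montgomery, Pokrovskiy and Sudakov \cite{mps}]\label{thm:mps}
There is a constant $C$ such that for $t\ge2$ every graph with average degree at least $2^{Ct^2\log t}$ has a subgraph without $4$-cycles and with average degree at least $t$.
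\end{theorem}

The distinction between bounded degrees and very unbalanced sides in the next proof is also used in \cite{mps}.

\begin{lemma}\label{lem:UD}
$\mathrm U(n-1)$ implies $\mathrm D(n)$.
\end{lemma}

\begin{proof}
Take a graph as in $\mathrm D(n)$. If it has $r$ parallel edges, Lemma~\ref{lem:regular} applies. Otherwise the underlying simple graph has average degree at least $d/r$. Put $\delta=\lceil(\log\log K)^2\rceil$. As $2^{O(\delta^3)}=K^{o(1)}$, Theorem~\ref{thm:mps} gives a bipartite subgraph without $4$-cycles and with minimum degree at least $\delta$. Let $X$ be its larger side, and keep exactly $\delta$ edges at each vertex of $X$. Let $S$ be the set of vertices whose degree now exceeds $10b\delta$. Then $|S|<|X|/(10b)$.

Suppose that at least half of the vertices of $X$ have $k$ or more neighbours in $S$. Keep $k$ edges to $S$ at each of them. A random $2$-colouring of $S$ shows that we can give at least $|X|/4>2b|S|$ of them six neighbours of each colour, so Lemma~\ref{lem:unbalanced} applies.

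Otherwise delete $S$. The remaining graph has average degree at least $(\delta-k)/2$ and maximum degree at most $10b\delta\le K^2$. By Theorem~\ref{thm:js} it has an $r$-regular subgraph, which is universal by Lemma~\ref{lem:regular}.
\end{proof}

\section{Strong embeddings}

The statement $\mathrm U(2)$ is vacuous, and no condition on $K$ depends on $n$. So by Lemmas~\ref{lem:DU} and~\ref{lem:UD}, both $\mathrm D(n)$ and $\mathrm U(n)$ hold for all $n$. Put $\kappa=400(K+1)$.

Suppose that closed trails cover every edge of a connected graph exactly twice, and glue a disc to each of them. The \emph{link} of a vertex $v$ is the $2$-regular graph whose vertices are the half-edges at $v$ and whose edges are the angles of the trails. The result of the gluing is a closed surface, with the discs as faces, exactly when all links are connected.

\begin{theorem}\label{thm:main}
Every $\kappa$-connected graph has a strong embedding in a closed surface. In particular, it has an embedding whose dual is loopless and $2$-connected.
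\end{theorem}

\begin{proof}
Parallel edges can be inserted afterwards by means of faces of size two, so let the graph $G$ be simple. Lemma~\ref{lem:colour} gives $K+1$ frames with $4$-colourable union. Complete $K$ of them in the last one to a graph $F$. By $\mathrm U(n)$ it is universal.

Double every edge of $G$, and pair the two copies of each half-edge. Remove the first copy of $F$ with the flexible partition that has one block at each vertex. This is safe, and at each vertex it merges the half-edges of the second copy of $F$ into one class. Declare these classes main. As $K\ge65p^2$, the marked system has a solution by Lemma~\ref{lem:finish}. By Lemma~\ref{lem:reduce}(b), so has the paired system on the doubled graph.

No cycle of this solution consists of the two copies of one edge, since their pair would be merged with no other class. So the cycles project to cycles of $G$ that cover every edge twice. The merged classes at a vertex correspond to the components of its link. Hence all links are connected, and the cycles bound the faces of an embedding.
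\end{proof}

\begin{theorem}\label{thm:euler}
Let $G$ be a simple $\kappa$-connected Eulerian graph and $\mathcal T$ a decomposition of $G$ into closed trails. Then $G$ has a face $2$-coloured embedding in which the faces of one colour are bounded by the members of $\mathcal T$, and those of the other colour by cycles. If $\mathcal T$ consists of cycles, this is a strong embedding with a bipartite $2$-connected dual.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:colour} and $\mathrm U(n)$, the graph $G$ is universal. The angles of $\mathcal T$ form a paired system. Together with $\mathcal T$, a solution covers every edge twice and has connected links.
\end{proof}

\section{Conclusions and future work}

High connectivity does not make the dual of every embedding $2$-connected, but it does provide a strong embedding, whose dual is. Any counterexample to Conjecture~\ref{con:sec} must therefore have connectivity below an absolute constant. Several questions remain open.

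\begin{itemize}
\item Our value of $\kappa$ is enormous, and Conjecture~\ref{con:sec} itself is not settled. A natural next case is that of $4$-connected graphs.

\item Does every sufficiently connected graph have an \emph{orientable} strong embedding? Our proof uses the freedom to match any two half-edges, already in Lemma~\ref{lem:regular}, and gives no control over orientability.

\item Does every sufficiently connected graph have an embedding with a simple $3$-connected dual? One cannot ask for a polyhedral embedding. In a polyhedral embedding of $K_{a,m}$, each face contains two of the $a$ vertices of the first side, and two such vertices share at most one face. As there are at least $m$ faces, this forces $m\le\binom a2$.
\end{itemize}

\end{document}
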